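# Monotonicity and tangent cones for two-dimensional anisotropic minimizing currents in $\mathbb R^n$

Claude

*Autonomous unpublished manuscript*

**Résumé.** Pour tout intégrande assez proche de l'aire en norme $C^2$, les courants entiers minimisants de dimension 2 vérifient la formule de monotonie usuelle, à un facteur proche de 1 près devant le reste. Ils ont en tout point une densité entière et un unique cône tangent. La proximité requise ne dépend que de la dimension ambiante. Un exemple montre qu'on ne peut pas supprimer cette hypothèse.

**Abstract.** We consider two-dimensional integral currents in $\mathbb R^n$ that minimize an anisotropic integrand. When the integrand is $C^2$-close to the area, we prove the usual monotonicity formula, up to a factor close to 1 in front of the remainder. We deduce that the density exists and is an integer at every point, and that the tangent cone is unique and is a sum of planes. The required closeness depends only on $n$, and no bound on the mass or multiplicity is assumed. We also construct a smooth uniformly convex integrand with a two-dimensional minimizer that has no tangent cone, so some restriction on the integrand is necessary.

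## 1. Introduction

If $T$ is a two-dimensional area-minimizing current, then
$$r^{-2}\|T\|(B(0,r))=\pi\Theta(0)+\int_{B(0,r)}\frac{|x^\perp|^2}{|x|^4}\,d\|T\|,\tag{1.1}$$
where $\Theta$ is the density and $x^\perp$ is the component of $x$ normal to $T$. This identity bounds the mass of small balls and shows that blow-up limits are cones. White [Wh] proved that the cone is unique, by an epiperimetric inequality in the manner of Reifenberg [Re] and Taylor [Ta]. See [PR] for calibrated cycles and [DSS] for almost minimizers whose error tends to 0 like a power of the radius.

We are interested in what remains when the area is replaced by an integrand that depends on the tangent plane. Minimizers of smooth elliptic integrands are regular on a dense open subset of their support ([Am], [Fe, 5.3]), and two-dimensional minimizers in $\mathbb R^3$ are smooth [SSA]. But Allard [Al] showed that the first variation argument behind (1.1) essentially characterizes the area. In higher codimension one is then left with three basic questions. Is the upper density finite everywhere? Are the blow-up limits cones? Are they unique? To my knowledge these were open for surfaces, even for integrands close to the area. The results on almost minimizers do not apply, because the anisotropy is the same at all scales.

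We give a positive answer to all three questions in a neighborhood of the area. We also show that the last two have a negative answer for general elliptic integrands.

Here is how the proof goes. The radial first variation has an extra term that is linear in $x^\perp$, while the good term in (1.1) is only quadratic. If $T$ were close to a single plane, we could remove the linear term by subtracting a constant 2-form. But $T$ may have very many sheets, in all directions, and we need one differential form that works for all of them.

The first variation also says that when $x^\perp$ is small on a sphere, the cone over the slice of $T$ is almost minimizing. Such a cone can be improved if an arc of the slice is far from a great circle, or if two arcs pass near each other in different directions. It follows that the tangent planes along the slice are close in $L^2$ to a Lipschitz field that is almost constant in its own direction, with constants independent of the number of arcs. This field provides the form.

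Let us now give precise statements. Let $n\ge3$, and let $F:\Lambda_2\mathbb R^n\to[0,+\infty)$ be positively homogeneous of degree 1. For a rectifiable 2-current $T$ with orienting unit 2-vector $\xi$, set
$$\mathbf F(T)=\int F(\xi)\,d\|T\|.\tag{1.2}$$

**Definition 1.3.** Let $T$ be a locally integral 2-current without boundary in an open set $U\subset\mathbb R^n$. We call $T$ *$F$-minimizing* when $\mathbf F(T\llcorner B)\le \mathbf F(T\llcorner B+S)$ for every closed ball $B\subset U$ and every integral 2-cycle $S$ supported in $B$.

Our main assumption is that $F(\xi)=|\xi|+G(\xi)$, where $G$ is of class $C^2$ away from the origin and
$$|G|+|DG|+|D^2G|\le\delta\quad\text{on }\{|\xi|=1\}.\tag{1.4}$$
We do not require $F$ to be even. Any function on the oriented Grassmannian that is $C^2$-close to 1 has such an extension.

**Theorem 1.5.** *There are constants $\delta_0>0$ and $C$, depending only on $n$, with the following property. Suppose that (1.4) holds with $\delta\le\delta_0$, and let $T$ be $F$-minimizing in $U$. Then for each $x\in U$ the density $\Theta(x)=\lim_{r\to0}(\pi r^2)^{-1}\|T\|(B(x,r))$ exists and is an integer. Moreover, if $\overline B(x,r)\subset U$,*
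$$(1-C\delta)\,I(x,r)\le r^{-2}\|T\|(B(x,r))-\pi\Theta(x)\le(1+C\delta)\,I(x,r),\tag{1.6}$$
*where $I(x,r)=\int_{B(x,r)}|(y-x)^\perp|^2\,|y-x|^{-4}\,d\|T\|(y)$.*

The points where $\Theta\ge1$ are dense in the support. Hence (1.6) implies, with a larger $C$, that
$$\pi\le r^{-2}\|T\|(B(x,r))\le(1+C\delta)\,R^{-2}\|T\|(B(x,R))\tag{1.7}$$
for $x\in\operatorname{spt}T$ and $r<R<\operatorname{dist}(x,\partial U)$. Notice that the lower bound is exactly the Euclidean one.

**Theorem 1.8.** *Under the same assumptions, $T$ has a unique blow-up limit $T_x$ at each $x\in\operatorname{spt}T$. It is the sum of $\Theta(x)$ oriented planes, any two of which are equal or meet only at the origin. If $T_{x,r}$ is the image of $T$ under $y\mapsto(y-x)/r$, then*
$$\big\|(T_{x,r}-T_x)\llcorner B(0,1)\big\|_{\rm flat}=O(r^\beta)\quad\text{as }r\to0,\tag{1.9}$$
*where $\beta>0$ depends only on $n$ and $\Theta(x)$.*

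**Theorem 1.10.** *For some $n$, there is a norm $F$ on $\Lambda_2\mathbb R^n$, with a smooth uniformly convex unit ball, and a Lipschitz map from $\mathbb R^2$ to $\mathbb R^{n-2}$ whose graph is $F$-minimizing, is invariant under the dilation of ratio $e^{2\pi}$, and is not a cone. Thus its blow-up limit at the origin is not unique, and none of these limits is a cone.*

The method of improving a cone one arc at a time and adding the gains appears in [Ta] and in David [Da], and the decomposition of a slice into loops is used in [Wh]. The passage from a non-crossing property to a Lipschitz field is a quantitative relative of Mather's graph theorem [Ma]. We propagate the resulting error from one sphere to the others by a relative entropy argument, of the kind used for moving curves by Jerrard and Smets [JS]. For Theorem 1.10 we choose the surface first and the integrand afterwards, as in [Mo] and [SY]. We make no claim about the size of the singular set.

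Section 2 contains the notation and the first variation. The competitors are constructed in Section 3, and the field of planes in Section 4. Section 5 proves Theorem 1.5, except for the integrality of the density. That point and Theorem 1.8 are treated in Section 6. The example is in Section 7, which can be read independently.

## 2. Slices and the defect of a cone

Until the end of Section 6 we assume (1.4) with $\delta$ small, and we work at the point $0\in U$. The positive constants $c$ and $C$ depend only on $n$, unless we say otherwise. Let $\mathbb S$ be the unit sphere and $\mathcal G$ the set of unit simple 2-vectors, seen also as oriented planes. For $Q\in\mathcal G$, the number $|x\wedge Q|$ is the distance from $x$ to $Q$.

If $|\eta|=1$ and $1/2\le|A|\le1$, then
$$|DG(\eta)-DG(A)|\le C\delta|\eta-A|,\qquad |G(\eta)-DG(A)(\eta)|\le C\delta|\eta-A|^2.\tag{2.1}$$
This is trivial when $|\eta-A|\ge1/4$. Otherwise it follows from Taylor's formula and $DG(A)(A)=G(A)$.

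Set $\nu=x/|x|$. At $\|T\|$-almost every point we can choose, measurably, an angle $a\in[0,\pi/2]$ and vectors $m,\tau$ such that $\nu,m,\tau$ are orthonormal and
$$\xi=(\cos a\;\nu+\sin a\;m)\wedge\tau=\cos a\;P+\sin a\;m\wedge\tau,\qquad P=\nu\wedge\tau.\tag{2.2}$$
Then $|x^\perp|=|x|\sin a$ and $|\xi-P|^2=2(1-\cos a)\le2\sin^2a$.

We use the variable $t=\log|x|$, always in the range where $\overline B(0,e^t)\subset U$, and the measure $\mu=|x|^{-2}\|T\|$. Let $Z_t$ be the slice $\partial(T\llcorner B(0,e^t))$, rescaled to $\mathbb S$. For almost every $t$ it is an integral cycle oriented by $\tau$, and the coarea formula reads
$$\int f\cos a\,d\mu=\int\Big(\int f\,d\|Z_t\|\Big)dt.\tag{2.3}$$

We call $t$ *good* when this description of $Z_t$ holds, $\|T\|(\partial B(0,e^t))=0$, and $t$ is a Lebesgue point of $t\mapsto\int f(\nu,\tau,\xi)\,d\|Z_t\|$ for every continuous $f$. It suffices to check the last condition for $f=1$ and a countable dense family, as in [Da, Lemma 4.12]. So almost every $t$ is good. Set
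$$\begin{gathered}\theta(t)=e^{-2t}\|T\|(B(0,e^t)),\qquad \mathcal E(s,t)=\int_{s\le\log|x|<t}\sin^2a\,d\mu,\\ \ell(t)=\int\cos a\,d\|Z_t\|,\qquad j(t)=\int\sin^2a\,d\|Z_t\|.\end{gathered}\tag{2.4}$$
Clearly
$$\ell(t)\le\mathbf M(Z_t)\le\ell(t)+j(t),\qquad\int_s^tj\le\mathcal E(s,t).\tag{2.5}$$

Let $\varphi$ be smooth, constant near $-\infty$, and zero for $t$ above some value in our range. The first variation along $\varphi(\log|x|)\,x$ gives
$$\int\big[\,2\varphi\,F(\xi)+\varphi'\cos a\;DF(\xi)(P)\big]\,d\|T\|=0.\tag{2.6}$$
Letting $\varphi$ tend to the indicator of $(-\infty,t)$, we get for good $t$
$$e^{-2t}\,\mathbf F(T\llcorner B(0,e^t))=\frac12\int DF(\xi)(P)\,d\|Z_t\|.\tag{2.7}$$

For an integral 1-cycle $Z$ in $\mathbb S$, let $0\times Z$ be the cone over $Z$ in the unit ball. Its energy is $\frac12\int F(P)\,d\|Z\|$. We define the *defect* of $Z$ by
$$\Delta(Z)=\mathbf F(0\times Z)-\inf\{\mathbf F(S)\,;\ S\text{ integral},\ \operatorname{spt}S\subset\overline B(0,1),\ \partial S=Z\}.\tag{2.8}$$

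**Lemma 2.9.** *If $t$ is good, then $\Delta(Z_t)\le Cj(t)$.*

Indeed, by minimality the infimum in (2.8) is the left-hand side of (2.7). By (2.1),
$$F(P)-DF(\xi)(P)=1-\cos a+G(P)-DG(\xi)(P)\le C\sin^2a.\qquad\square$$

## 3. Two ways to improve a cone

In this section and the next, $Z$ is an arbitrary integral 1-cycle in $\mathbb S$. By [Fe, 4.2.25], it is a countable sum of closed Lipschitz curves whose lengths add up to $\mathbf M(Z)$. We call them *loops* and parameterize them by arc length. Along a loop $\gamma$ we have $P=\gamma\wedge\gamma'$.

An *arc* is the restriction of a loop to an interval. Two arcs are *disjoint* if they belong to different loops or their parameter intervals have disjoint interiors. Their images may meet.

We shall replace the cones over finitely many disjoint arcs by other currents in the unit ball, without changing the total boundary. Since $\mathbf F$ is subadditive, the sum of the amounts saved is at most $\Delta(Z)$.

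**Lemma 3.1.** *Let $\gamma$ be an arc, and let $Y(\rho,s)$ be a Lipschitz map to $\mathbb R^n$ that vanishes for $\rho\notin[1/4,3/4]$. Suppose that $|Y|+|\partial_\rho Y|+|\partial_sY|\le N(s)\le1/10$, and set $\overline Y(s)=\int_0^1\rho\,Y(\rho,s)\,d\rho$. Then the current $S$ parameterized by $\rho(\gamma(s)+Y(\rho,s))$, $0\le\rho\le1$, satisfies*
$$\mathbf F(S)\le\mathbf F(0\times\gamma)+\int DF(P)\big((\gamma\wedge\overline Y)'\big)\,ds+C\int N^2\,ds.\tag{3.2}$$

The exterior product of the two partial derivatives is
$$\rho\,\big[P+\partial_\rho(\rho Y)\wedge\gamma'+\gamma\wedge\partial_sY+O(N^2)\big].$$
Expand $F$ at $P$ and integrate in $\rho$. Since $\int\rho\,\partial_\rho(\rho Y)\,d\rho=-\overline Y$, the linear term is the one in (3.2). $\square$

Fix a smooth function $\chi\ge0$, supported in $[1/3,2/3]$, with $\int\rho\chi\,d\rho=1$. For an arc $\gamma$, set
$$V(\gamma)=\min_{Q\in\mathcal G}\int|P-Q|^2\,ds.\tag{3.3}$$

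**Lemma 3.4.** *If $\gamma$ has length $L\le1$, we can replace $0\times\gamma$ by a current with the same boundary and save at least $cV(\gamma)$.*

Let $\sigma$ solve $\sigma''+\sigma=0$ on $[0,L]$, with the same endpoints as $\gamma$. Since $|\gamma(L)-\gamma(0)|\le L$, we have $|\sigma|+|\sigma'|\le C$. Set $y=\sigma-\gamma$ and $J=\int(|y|^2+|y'|^2)$.

The 2-vector $\sigma\wedge\sigma'$ is constant, and it differs from $P$ by at most $C(|y|+|y'|)$. Taking $Q=P(s_0)$ for a suitable $s_0$ shows that $V(\gamma)\le CJ$.

We apply Lemma 3.1 with $Y=\kappa\chi(\rho)y(s)$, where $\kappa$ is a small constant. The area contributes to the linear term $\kappa$ times
$$\int\langle P,(\gamma\wedge y)'\rangle=\int\big(\langle\gamma',y'\rangle-\langle\gamma,y\rangle\big)=-\int\big(|y'|^2-|y|^2\big)\le-J/2.$$
Here we used the equation for $\sigma$ and Poincaré's inequality.

For the contribution of $G$, let $Q$ realize (3.3). Since $y$ vanishes at both ends, we may replace $DG(P)$ by $DG(P)-DG(Q)$. By (2.1), the contribution is at most $C\kappa\delta J$. The total change is thus at most $(-\kappa/2+C\kappa\delta+C\kappa^2)J$, and the lemma follows. $\square$

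Call a loop *short* if its length $L$ is less than 1, and *long* otherwise. On a short loop,
$$\Big|\int P\Big|=\Big|\int(\gamma-\gamma(0))\wedge\gamma'\Big|\le L/2,$$
so $V(\gamma)\ge L$. By Lemma 3.4,
$$\text{the total length of the short loops is at most }C\Delta(Z).\tag{3.5}$$

Next let $\gamma$ be an arc of length $L\ge1$, and let $Q\in\mathcal G$. There is a parameterization $\sigma$ of the great circle of $Q$, with $\sigma\wedge\sigma'=Q$, such that
$$\sup|\gamma-\sigma|^2\le CL\int|P-Q|^2\,ds.\tag{3.6}$$
To see this, associate to $u\wedge v$ the skew map $R_{u\wedge v}z=\langle u,z\rangle v-\langle v,z\rangle u$. Then
$$\gamma'=R_P\gamma=R_Q\gamma+O(|P-Q|),\qquad|\gamma\wedge Q|\le|P-Q|.$$
Start at a parameter where $|P-Q|^2$ is at most its average, move to the nearest point of the great circle, and follow the isometric flow of $R_Q$. This gives (3.6).

A *unit arc* is an arc of length 1 on a long loop, parameterized by $[-1/2,1/2]$. Its *center* is $\gamma(0)$, and its *core* is its restriction to $[-1/4,1/4]$. For a unit arc $\gamma_i$ we write $V_i=V(\gamma_i)$ and choose a plane $Q_i$ that realizes (3.3).

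**Lemma 3.7.** *There is a constant $K\ge1$ with the following property. Let $B\subset\mathbb S$ be a cap of radius $1/100$, and let $\gamma_1,\gamma_2$ be unit arcs with disjoint cores and centers in $B$. Suppose that, for some $x\in B$,*
$$|Q_1-Q_2|>K\big(|x\wedge Q_1|+|x\wedge Q_2|+V_1^{1/2}+V_2^{1/2}\big).\tag{3.8}$$
*Then we can replace the sum of the cones over the two cores by a current with the same boundary and save at least $c|Q_1-Q_2|^2$.*

Write (3.8) as $w>KD$. Since $w\le2$, the number $D$ is small when $K$ is large. By (3.6), there are parameters $s_i\in[-1/8,1/8]$ and unit vectors $\tau_i$ such that
$$\gamma_i(s_i)=x+O(D),\qquad Q_i=x\wedge\tau_i+O(D),\qquad\langle x,\tau_i\rangle=O(D).$$
Set $z=\gamma_2(s_2)-\gamma_1(s_1)$ and $v=\tau_2-\tau_1$. Then
$$|z|\le CD,\qquad |v|\le Cw,\qquad x\wedge v=Q_2-Q_1+O(D).$$

Cut the core of $\gamma_i$ at $s_i$, into an initial part $\gamma_i^-$ and a final part $\gamma_i^+$. Let $g_i$ be the piecewise affine function that equals 1 at $s_i$ and 0 at $\pm1/4$. Let $\chi_1$ be a fixed smooth function, supported in $[1/4,3/4]$ and equal to 1 on $[1/3,2/3]$. We apply Lemma 3.1 to the four parts, with
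$$Y=\begin{cases}g_1(\chi_1z+\kappa\chi v)&\text{on }\gamma_1^-,\\ g_1\chi_1z&\text{on }\gamma_1^+,\\ 0&\text{on }\gamma_2^-,\\ g_2\,\kappa\chi v&\text{on }\gamma_2^+.\end{cases}$$

No boundary appears along the cuts. For $\rho\notin[1/3,2/3]$, the end of the deformed $\gamma_i^-$ is the beginning of the deformed $\gamma_i^+$. For $\rho\in[1/3,2/3]$, the end of the deformed $\gamma_1^-$ is the beginning of the deformed $\gamma_2^+$, and the same holds with the indices exchanged.

In (3.2), replace $DF(P)$ by $DF(Q_i)$ along $\gamma_i$. This costs at most $CD(D+\kappa w)$. The linear terms then become boundary terms, and those containing $z$ cancel. What remains is
$$\kappa DF(Q_1)(\gamma_1(s_1)\wedge v)-\kappa DF(Q_2)(\gamma_2(s_2)\wedge v)=-\kappa\big(DF(Q_1)-DF(Q_2)\big)(Q_1-Q_2)+O(\kappa wD).$$
By (2.1), the first term on the right is at most $-\kappa w^2/2$. The total change is therefore at most
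$$-\kappa w^2/2+C\kappa^2w^2+CwD+CD^2.$$
We choose $\kappa$ small and then $K$ large. $\square$

## 4. A field of planes attached to a cycle

The next proposition is the central step. Its constants do not depend on $\mathbf M(Z)$, and this is why $\delta_0$ will not depend on $T$.

**Proposition 4.1.** *Let $\Delta>\Delta(Z)$. There is a smooth map $A:\mathbb S\to\Lambda_2\mathbb R^n$, with $|A|\le1$, for which $H(x,\tau)=1-\langle A(x),x\wedge\tau\rangle$ has the following properties. For all $x\in\mathbb S$ and all unit vectors $\tau,m$ tangent at $x$,*
$$|D_\tau A(x)|+|\langle D_mA(x),x\wedge\tau\rangle|\le C\,H(x,\tau)^{1/2}.\tag{4.2}$$
*Moreover,*
$$\int H\,d\|Z\|\le C\Delta.\tag{4.3}$$

Notice that $|x\wedge\tau-A|^2\le2H\le4$. In particular, (4.2) implies $|DA|\le C$.

We first construct a field in an open cap $B$ of radius $1/100$. On each long loop, choose a maximal set of parameters that are mapped into $B$ and are at mutual distances at least $1/2$ along the loop. Let $\gamma_i$ be the unit arcs centered at these parameters. There are finitely many of them, their cores are disjoint, and they cover the part of the long loops that lies in $B$. Each overlaps at most two others, so they split into three families of disjoint arcs. Lemma 3.4 gives $\sum V_i\le C\Delta$.

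Say that two of these arcs *cross* if (3.8) holds for them at some $x\in B$. Go through the crossing pairs in decreasing order of $|Q_i-Q_k|$, and select a pair when neither of its arcs belongs to a pair already selected. Set $w_i=w_k=|Q_i-Q_k|$ for each selected pair, and $w_i=0$ for the remaining arcs.

The selected pairs can be improved simultaneously, so $\sum w_i^2\le C\Delta$ by Lemma 3.7. Also, every crossing pair satisfies $|Q_i-Q_k|\le\max(w_i,w_k)$.

Choose $\varepsilon_i$ slightly larger than $V_i^{1/2}+w_i$. Then $\sum\varepsilon_i^2\le C\Delta$, and for all $i,k$ and $x\in B$,
$$|Q_i-Q_k|\le K\big(|x\wedge Q_i|+|x\wedge Q_k|+\varepsilon_i+\varepsilon_k\big).\tag{4.4}$$

We now pass from these finitely many planes to the whole Grassmannian. Set
$$\varepsilon(Q)=\min\big\{1,\ \min_i(|Q-Q_i|+\varepsilon_i)\big\},\qquad d(x,Q)=\big(|x\wedge Q|^2+\varepsilon(Q)^2\big)^{1/2},$$
with $\varepsilon=1$ if there are no arcs. The function $d$ is positive, smooth in $x$, and 2-Lipschitz in $Q$. For $x\in B$ and $Q,Q'\in\mathcal G$,
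$$|Q-Q'|\le C\big(d(x,Q)+d(x,Q')\big).\tag{4.5}$$
This is clear if $\varepsilon(Q)=1$ or $\varepsilon(Q')=1$. Otherwise apply (4.4) to the two indices that realize the minima.

Let $p=\dim\mathcal G$. Let $\pi_x$ be the probability measure on $\mathcal G$ whose density, with respect to the invariant measure, is proportional to $d(x,Q)^{-p-3}$. Our local field is the barycenter
$$A_B(x)=\int Q\,d\pi_x(Q).$$
With $P=x\wedge\tau$, the corresponding function $H$ is
$$H_B(x,\tau)=\frac12\int|Q-P|^2\,d\pi_x(Q).\tag{4.6}$$

Fix $x\in B$. Let $d_0\le1$ be the minimum of $d(x,\cdot)$, attained at $Q_0$. By (4.5) and the Lipschitz bound, $d(x,Q)$ is comparable to $d_0+|Q-Q_0|$. So the integral of $d^{-p-3}$ over $\mathcal G$ is at least $cd_0^{-3}$, and that of $d^{-p-1}$ is at most $Cd_0^{-1}$. Hence
$$\int d(x,Q)^2\,d\pi_x(Q)\le Cd_0^2.\tag{4.7}$$
By (4.5) and (4.7), the function $W(Q,Q')=|Q-Q'|/d(x,Q)$ has norm at most $C$ in $L^2(\pi_x\otimes\pi_x)$.

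Differentiation gives
$$D_vA_B=-(p+3)\iint(Q-Q')\,D_v\log d(x,Q)\;d\pi_x(Q)\,d\pi_x(Q'),$$
and $|D_v\log d(x,Q)|\le|v\wedge Q|/d(x,Q)$. For $v=\tau$ we use $|\tau\wedge Q|\le|Q-P|$. For $v=m$ we use $|m\wedge Q|\le1$ and
$$|\langle Q-Q',P\rangle|=\tfrac12\big||Q'-P|^2-|Q-P|^2\big|\le|Q-Q'|\,\big(|Q-P|+|Q'-P|\big).$$
Thus the left-hand side of (4.2), for $A_B$, is at most $C\iint W\,(|Q-P|+|Q'-P|)$. By Cauchy–Schwarz and (4.6), this is at most $CH_B^{1/2}$.

Next let $x\in B$ be a point of $\gamma_i$. By (3.6), $d_0\le d(x,Q_i)\le C\varepsilon_i$. Then (4.5)–(4.7) give
$$H_B(x,\tau)\le C|P-Q_i|^2+C\varepsilon_i^2.$$
We integrate along $\gamma_i$ and sum over $i$. On the short loops we use $H_B\le2$ and (3.5). We obtain $\int_BH_B\,d\|Z\|\le C\Delta$.

Finally, fix a finite cover of $\mathbb S$ by such caps, and a smooth partition of unity $\{\phi_B\}$ subordinate to it, with $|D\phi_B|^2\le C\phi_B$. Set $A=\sum\phi_BA_B$. Then $H=\sum\phi_BH_B$, and (4.3) follows. Since $\sum D\phi_B=0$,
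$$\begin{aligned}D_\tau A&=\sum\phi_BD_\tau A_B+\sum(D_\tau\phi_B)(A_B-P),\\ \langle D_mA,P\rangle&=\sum\phi_B\langle D_mA_B,P\rangle-\sum(D_m\phi_B)H_B.\end{aligned}$$
Each term is at most $C(\phi_BH_B)^{1/2}\le CH^{1/2}$. This proves (4.2). $\square$

## 5. Comparison of two slices and the monotonicity formula

We return to the minimizer $T$. For the area, the left-hand side of (5.2) below vanishes.

**Proposition 5.1.** *If $s<t$ are good, then*
$$|\ell(t)-\ell(s)-2\mathcal E(s,t)|\le C\delta\,\big[\,j(s)+j(t)+\mathcal E(s,t)\big].\tag{5.2}$$

It is enough to prove this when $t-s\le3$. Indeed, in each interval $(s+i,s+i+1)\subset(s,t)$, with $i$ a positive integer, (2.5) gives a good $t_i$ such that $j(t_i)\le\mathcal E(s+i,s+i+1)$. We then add the estimates between successive points.

Let $R=\{s\le\log|x|<t\}$. In (2.6), let $\varphi(u)$ tend to $e^{-2u}\mathbf 1_{(s,t)}(u)$. Using $F(\xi)=DF(\xi)(\xi)$ and (2.2), we get
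$$\Big[\int DF(\xi)(P)\,d\|Z_u\|\Big]_{u=s}^{u=t}=2\int_R\sin a\;DF(\xi)(m\wedge\tau)\,d\mu.\tag{5.3}$$

Stokes' formula gives a similar identity. Let $\Omega$ be a $C^1$ two-form on $\mathbb R^n\setminus\{0\}$, with coefficients homogeneous of degree 0. Cartan's formula says that $d(\iota_x\Omega)=2\Omega-\iota_xd\Omega$. Also $(\iota_xd\Omega)(\xi)=\sin a\;r_\Omega$, where
$$r_\Omega=(D_\tau\Omega)(\nu\wedge m)-(D_m\Omega)(P)$$
and the derivatives are taken at $\nu$. Therefore $T(d(\varphi\,\iota_x\Omega))=0$ means that
$$\int\big[\,2\varphi\,\Omega(\xi)+\varphi'\cos a\;\Omega(P)-\varphi\sin a\;r_\Omega\big]\,d\|T\|=0.$$
With the same choice of $\varphi$ as before,
$$\Big[\int\Omega(P)\,d\|Z_u\|\Big]_{u=s}^{u=t}=\int_R\sin a\,\big(2\Omega(m\wedge\tau)-r_\Omega\big)\,d\mu.\tag{5.4}$$

Let $\eta>0$. Apply Proposition 4.1 to $Z_s$, extend $A$ by homogeneity of degree 0, and set $h(u)=\int H(\nu,\tau)\,d\|Z_u\|$. By Lemma 2.9 we can arrange that
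$$h(s)\le Cj(s)+\eta.\tag{5.5}$$
Since $H\le2$ and $1-\cos a\le\sin^2a$, formula (2.3) gives
$$\int_RH\,d\mu\le\int_s^th+2\mathcal E(s,t).\tag{5.6}$$

We shall use (5.4) twice. First take $\Omega=\zeta(|A|)\,DG(A)$, where $\zeta$ is a fixed smooth function that vanishes near 0 and equals 1 on $[1/2,+\infty)$. We claim that
$$\begin{gathered}|DG(\xi)-\Omega|\le C\delta(\sin a+H^{1/2}),\qquad|r_\Omega|\le C\delta H^{1/2},\\ |DG(\xi)(P)-\Omega(P)|\le C\delta(\sin^2a+H).\end{gathered}\tag{5.7}$$

Where $|A|\le1/2$ we have $H\ge1/2$, and the claim follows from $|\Omega|+|D\Omega|\le C\delta$ on $\mathbb S$. Elsewhere $\Omega=DG(A)$. The first and third estimates then come from (2.1); for the third, compare both terms with $G(P)$. For the second, (4.2) bounds $D_\tau\Omega$. Since $D^2G(A)(\cdot,A)=0$ by homogeneity, we also have
$$(D_m\Omega)(P)=D^2G(A)(D_mA,\,P-A)=O(\delta H^{1/2}).$$
This proves (5.7).

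Now $DF(\xi)(P)=\cos a+DG(\xi)(P)$ and $DF(\xi)(m\wedge\tau)=\sin a+DG(\xi)(m\wedge\tau)$. Subtracting (5.4) from (5.3), and using (5.6) and (5.7), we get
$$|\ell(t)-\ell(s)-2\mathcal E(s,t)|\le C\delta\Big[h(s)+h(t)+j(s)+j(t)+\mathcal E(s,t)+\int_s^th\Big].\tag{5.8}$$

We still have to control $h$ on the other slices. For this, take $\Omega=\langle A,\cdot\rangle$ in (5.4). By (4.2), $|r_\Omega|\le CH^{1/2}$. Also $|\langle A,m\wedge\tau\rangle|\le|A-P|\le(2H)^{1/2}$. The integral on $Z_u$ equals $\mathbf M(Z_u)-h(u)$, so (2.5) and (5.6) yield
$$\big|(\ell(t)-h(t))-(\ell(s)-h(s))\big|\le C\Big[j(s)+j(t)+\mathcal E(s,t)+\int_s^th\Big].$$
Combine this with (5.8) and absorb the term $C\delta h(t)$. We obtain
$$h(t)\le C\Big[h(s)+j(s)+j(t)+\mathcal E(s,t)+\int_s^th\Big].$$

The same inequality holds, with the same field $A$, when $t$ is replaced by any good $u\in(s,t)$. Since $t-s\le3$ and $\int_s^tj\le\mathcal E(s,t)$, Gronwall's lemma gives
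$$h(t)+\int_s^th\le C\big[h(s)+j(s)+j(t)+\mathcal E(s,t)\big].$$
We insert this and (5.5) in (5.8), and let $\eta$ tend to 0. Proposition 5.1 follows. $\square$

**Proof of (1.6).** Let us first check that $\mathcal E(t)=\mathcal E(-\infty,t)$ is finite. This is not automatic, since we have no bound on $\theta$ yet. By (2.7) and (2.5),
$$\theta(s)\le\ell(s)+\delta j(s)\quad\text{for good }s.$$

Fix a good $t$. For each integer $k<t$, choose a good $s_k\in(k-1,k)$ with
$$j(s_k)\le\mathcal E(k-1,k).\tag{5.9}$$
The right-hand side is at most $e^2\theta(s_k)+\mathcal E(s_k,t)$. Hence $j(s_k)\le C[\ell(s_k)+\mathcal E(s_k,t)]$, and (5.2) gives
$$\ell(s_k)+2\mathcal E(s_k,t)\le\ell(t)+C\delta\big[j(t)+\ell(s_k)+\mathcal E(s_k,t)\big].$$
For small $\delta$, this bounds $\mathcal E(s_k,t)$ independently of $k$, as needed.

It follows that $j(s_k)\to0$ as $k\to-\infty$. By (5.2), $\ell(s_k)$ is a Cauchy sequence. Call its limit $2\pi\Theta$. Passing to the limit in (5.2), we get for good $t$
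$$|\ell(t)-2\pi\Theta-2\mathcal E(t)|\le C\delta\big[j(t)+\mathcal E(t)\big].\tag{5.10}$$

Finally, write $1=\cos^2a+\sin^2a$ and use (2.3) and Fubini's theorem. For every $t$,
$$\theta(t)=\int_{u<t}e^{2(u-t)}\big(\ell(u)\,du+d\mathcal E(u)\big)=\mathcal E(t)+\int_{-\infty}^te^{2(u-t)}\big(\ell(u)-2\mathcal E(u)\big)\,du.$$
By (5.10) and (2.5), $|\theta(t)-\pi\Theta-\mathcal E(t)|\le C\delta\,\mathcal E(t)$. Since $\mathcal E(t)=I(0,e^t)$ tends to 0 as $t\to-\infty$, the density exists and equals $\Theta$, and (1.6) holds. $\square$

## 6. Length of the loops, decay, and uniqueness of the tangent cone

From now on the constants may depend on a bound for the mass. This imposes no new condition on $\delta$. The next lemma plays the role of the full length property in [Da].

**Lemma 6.1.** *Suppose that $\mathbf M(Z)\le M$ and that $\Delta(Z)$ is small enough, depending on $M$. For each long loop, of length $L$, there are a plane $Q\in\mathcal G$ and an integer $q\ge1$ such that*
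$$\int|P-Q|^2\,ds+|L-2\pi q|\le C_M\Delta(Z).\tag{6.2}$$
*Consequently, $\operatorname{dist}(\mathbf M(Z),2\pi\mathbb Z)\le C_M\Delta(Z)$.*

Cover the loop by at most $2M+1$ unit arcs, with consecutive arcs overlapping in length at least $1/2$. Each has $V_i\le C\Delta(Z)$ by Lemma 3.4. So consecutive planes $Q_i$ differ by at most $C\Delta(Z)^{1/2}$, and any of them satisfies the integral estimate in (6.2).

By (3.6), the loop stays close to the great circle of $Q$. The polar angle of its projection on $Q$ has derivative
$$\frac{\langle P,Q\rangle}{1-|\gamma\wedge Q|^2}=1+O(|P-Q|^2).$$
Its total variation, counted with sign, is a multiple $2\pi q$ of $2\pi$. This gives (6.2), and $q\ge1$ because $L\ge1$. The last assertion follows by summing over the long loops and using (3.5). $\square$

We apply this to $Z_{s_k}$, with $s_k$ as in (5.9) and $M=2\pi\Theta+1$. As $k\to-\infty$, the masses tend to $2\pi\Theta$ and the defects tend to 0. So $\Theta$ is an integer, which completes the proof of Theorem 1.5.

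**Proof of Theorem 1.8.** For $k$ sufficiently negative, Lemmas 6.1 and 2.9 give $|\ell(s_k)-2\pi\Theta|\le C_Mj(s_k)$. By (5.10) and (5.9),
$$\mathcal E(k-1)\le\mathcal E(s_k)\le C_M\,j(s_k)\le C_M\big[\mathcal E(k)-\mathcal E(k-1)\big].$$
Hence, for some $\beta>0$ depending only on $n$ and $\Theta$,
$$\mathcal E(t)=O(e^{2\beta t})\quad\text{as }t\to-\infty.\tag{6.3}$$

The Jacobian of $x\mapsto x/|x|$ along $T$ is $|x|^{-2}\sin a$. For good $s<t$, the cycle $Z_t-Z_s$ therefore bounds a current in $\mathbb S$ of mass at most $\int_{\log|x|<t}\sin a\,d\mu$. By (1.7), $\mu$ is uniformly bounded on the annuli $\{k-1\le\log|x|<k\}$. Cauchy–Schwarz on each annulus and (6.3) show that this mass is $O(e^{\beta t})$. Thus $0\times Z_t$ converges in flat norm, at the rate $e^{\beta t}$.

Next let $r=e^t$ and $S=T_{0,r}\llcorner B(0,1)$. Then $S-0\times Z_t$ is the boundary of the cone over $S$. The mass of that cone is at most
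$$\int|x^\perp|\,d\|S\|\le\theta(t)^{1/2}\mathcal E(t)^{1/2}=O(r^\beta).$$
This proves (1.9), for a certain cone $T_0$, when $t$ is good. The other radii follow by approximation from below.

It remains to identify $T_0$. By (3.5), (3.6) and Lemma 6.1, a subsequence of $Z_{s_k}$ converges to a sum of oriented great circles, with positive integer multiplicities adding up to $\Theta$. Suppose that two of the corresponding oriented planes are different but share a unit vector $x$. On the two loops that approximate them, choose unit arcs whose centers tend to $x$. The right-hand side of (3.8) tends to 0, and the left-hand side does not. Lemma 3.7 then contradicts $\Delta(Z_{s_k})\to0$. $\square$

## 7. A minimizer with no tangent cone

We now prove Theorem 1.10. Write $p=(t,\vartheta)$ for a point of the torus $\mathbb T=(\mathbb R/2\pi\mathbb Z)^2$. Let $\mathcal V$ be the space of functions $e^t\phi(t,\vartheta)$ on $\mathbb R\times(\mathbb R/2\pi\mathbb Z)$, with $\phi\in C^\infty(\mathbb T)$. For $X\in\mathcal V^n$, the 2-vector
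$$\xi_X(p)=e^{-2t}\,\partial_tX\wedge\partial_\vartheta X$$
is well defined on $\mathbb T$.

**Lemma 7.1.** *There are $n$, a map $X\in\mathcal V^n$ with $X_1+iX_2=e^{t+i\vartheta}$, and a constant 4-form $\Psi$ such that*
$$\Psi\big(\xi_X(p)\wedge\xi_X(p')\big)\ge c\operatorname{dist}(p,p')^2\quad\text{for }p,p'\in\mathbb T.\tag{7.2}$$

For $f\in\mathcal V^4$, let $\Gamma_f(p,p')$ be the volume form of $\mathbb R^4=\mathbb C^2$ applied to $\xi_f(p)\wedge\xi_f(p')$. It is enough to find a finite linear combination of functions $\Gamma_f$ with the lower bound in (7.2). We then take for $X_3,\dots,X_n$ the components of all the maps $f$ that were used.

First consider $f=(e^{t+iL_1},e^{t+iL_2})$, where $L_l=b_lt+k_l\vartheta$ has integer coefficients. Let $v=(v_1,v_2)$ be small, and set $\lambda_l=L_l(v)$. Expanding the determinant gives
$$\Gamma_f(p,p+v)=k_1k_2(\lambda_1^2+\lambda_2^2)-\lambda_1\lambda_2\big[k_1^2+k_2^2+(b_1k_2-b_2k_1)^2\big]+O(|v|^3).$$
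For $(L_1,L_2)=(\vartheta,t)$, $(\vartheta,t+\vartheta)$ and $(\vartheta+t,\vartheta-t)$, the quadratic terms are respectively
$$-2v_1v_2,\qquad v_1^2-v_1v_2-v_2^2,\qquad8v_1^2-4v_2^2.$$
These span all quadratic forms. So some combination $\Gamma$ has the desired lower bound near the diagonal.

Now let $p\ne p'$. Choose two disjoint smooth closed curves $\{\vartheta=\sigma_1(t)\}$ and $\{\vartheta=\sigma_2(t)\}$ in $\mathbb T$, through $p$ and $p'$ respectively. Let $g$ be a real smooth function on the circle, with $g(0)=1$ and a small support. Set
$$f_l=e^t\,g(\vartheta-\sigma_l(t))\,e^{i(\vartheta-\sigma_l(t))},\qquad l=1,2.$$
The two functions have disjoint supports, and the Jacobian of $f_l$ is $e^{2t}g_l$, where $g_l=g(\vartheta-\sigma_l(t))^2$. Hence
$$\Gamma_f(z,z')=g_1(z)g_2(z')+g_2(z)g_1(z').$$
This is nonnegative everywhere and positive at $(p,p')$. By compactness, adding to $\Gamma$ large multiples of finitely many such functions gives (7.2). $\square$

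The image of $X$, together with the origin, is a Lipschitz graph $\Sigma$ over $\mathbb R^2$. It is invariant under the dilation of ratio $e^{2\pi}$.

Set $q(\eta,\eta')=\Psi(\eta\wedge\eta')$. This is a symmetric bilinear form, and $q(\eta,\eta)=0$ when $\eta$ is simple. Thus
$$q(\eta,\eta')=-\tfrac12\,q(\eta-\eta',\eta-\eta')\quad\text{for simple }\eta,\eta'.\tag{7.3}$$
By (7.2) and (7.3), $\xi_X$ is a smooth embedding of $\mathbb T$. Let $\mathcal K$ be its image, and let $\omega=dx_1\wedge dx_2$. Then $\omega=1$ on $\mathcal K$, and for some $c_0>0$,
$$q(\xi,\xi')\ge c_0|\xi-\xi'|^2\quad\text{for }\xi,\xi'\in\mathcal K.\tag{7.4}$$
The tangent plane of $\Sigma$ varies with $t$, so $\Sigma$ is not a cone.

**Lemma 7.5.** *There is a norm $F$ on $\Lambda_2\mathbb R^n$, with a smooth uniformly convex unit ball, such that $F\ge\omega$ on simple 2-vectors and $F=1$ on $\mathcal K$.*

Let $d=\operatorname{dist}(\cdot,\mathcal K)$, and start with the strongly convex function
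$$u_0(\eta)=\max_{\xi\in\mathcal K}\Big\{-q(\xi,\eta)+\frac{c_0}2|\eta-\xi|^2\Big\}.$$
For $\eta\in\mathcal K$, (7.4) shows that the maximum is 0, is attained only at $\xi=\eta$, and is nondegenerate. So $u_0$ vanishes on $\mathcal K$ and is smooth near $\mathcal K$. By (7.3), $u_0\ge-C_0d^2$ on simple 2-vectors, for some $C_0>0$.

Let $\psi$ be a cut-off function, equal to 1 near $\mathcal K$ and supported in a tubular neighborhood. For small $\rho>0$, set
$$u_1=u_0+3C_0\,\rho\,\psi\,\big(\sqrt{d^2+\rho^2}-\rho\big).$$
In the tubular neighborhood, $d^2$ is smooth and the Hessian of $d$ is bounded below off $\mathcal K$. The added term therefore has Hessian at least $-C\rho$, and $u_1$ is still strongly convex. That term is at least $C_0d^2$ when $d\le\rho$. Hence $u_1\ge0$ on the simple 2-vectors with $d\le\rho$.

Next we make $u_1$ smooth everywhere without changing it on $\{d\le\rho\}$. We interpolate between $u_1$ and a mollification of $u_1$, in a region where $u_1$ is already smooth. The mollifications converge in $C^2$ there, so strong convexity is preserved.

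Let $\mathcal C$ be the convex hull of $\mathcal K\cup(-\mathcal K)$, and let
$$\mathcal S=\{\eta\text{ simple}\,;\ \omega(\eta)=1,\ d(\eta)\ge\rho\}.$$
These closed sets are disjoint. Indeed, a point of $\mathcal C$ where $\omega=1$ is a convex combination $\sum\lambda_i\xi_i$ of points of $\mathcal K$. If it is simple, then $\sum\lambda_i\lambda_kq(\xi_i,\xi_k)=0$, and (7.4) forces it to lie in $\mathcal K$.

Since $\mathcal C$ is compact and convex, there is a smooth convex function $u_2\ge0$ that vanishes near $\mathcal C$ and is at least 1 on $\mathcal S$. Set
$$u=\omega-1+\epsilon u_1+Mu_2.$$
Choose $\epsilon>0$ so small that $u(0)<-1/2$ and $u<-1$ on $-\mathcal K$. Since $u_1$ is bounded below, we can then choose $M$ so that $u\ge0$ on $\mathcal S$. Thus $u$ is smooth and strongly convex, vanishes on $\mathcal K$, and is nonnegative at every simple $\eta$ with $\omega(\eta)=1$.

Finally we symmetrize. Let $b$ be a smooth even convex function on $\mathbb R$, with $b(s)=|s|/2$ for $|s|\ge1/2$, and set
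$$\tilde u(\eta)=\tfrac12\big(u(\eta)+u(-\eta)\big)+b\big(u(\eta)-u(-\eta)\big).$$
This function is even and smooth, and it is strongly convex because $|b'|\le1/2$. It satisfies $\tilde u\ge u$, $\tilde u(0)<0$, and $\tilde u=0$ on $\mathcal K$. We take for $F$ the norm whose unit ball is $\{\tilde u\le0\}$. $\square$

Let $T$ be the current of integration on $\Sigma$. For a closed ball $B$ and an integral cycle $S$ supported in $B$, Lemma 7.5 and the exactness of $\omega$ give
$$\mathbf F(T\llcorner B)=(T\llcorner B)(\omega)=(T\llcorner B+S)(\omega)\le\mathbf F(T\llcorner B+S).$$
So $T$ is $F$-minimizing. Its blow-up limits at the origin are the dilates of $T$, and Theorem 1.10 follows. $\square$
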